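\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PV}{\mathrm{PV}\!\!\int}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\Freg}{F^{\mathrm{reg}}}
\DeclareMathOperator{\Rem}{Rem}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The double scaling limit of the free energy\\ of $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the partition function of a $\beta$-ensemble up to a factor
$1+O(N^{-c})$, for every $\beta>0$. The potential is real analytic and confines
the particles to one interval, but the equilibrium density may vanish to any
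order inside the interval and at its ends. Each such zero contributes an explicit
multiple of $\log N$ to the free energy. In the double scaling limit it also
contributes a function of the scaling parameters, which depends on $\beta$ and
on the type of the zero but not on the potential. This generalizes the
Tracy--Widom term found by Bleher and Its for $\beta=2$ and a quartic potential,
and it carries the expansion of Borot and Guionnet, through the constant order,
to singular potentials.

The proof uses no integrable structure. Loop equations describe the free energy
until the potential is very close to being singular. The rest of the way is
covered by comparing ensembles with different numbers of particles through the
FKG inequality.
\end{abstract}

\section{Introduction}

This paper is about the large $N$ behavior of
\begin{equation}\label{Z}
 Z_N(V)=\int_{\R^N}\prod_{i<j}|x_i-x_j|^\beta\prod_{i=1}^N
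 e^{-\frac{\beta N}{2}V(x_i)}\,dx,\qquad \beta>0 .
\end{equation}
For $\beta=1,2,4$ this is, up to an explicit factor, an integral over real
symmetric, Hermitian or self-dual matrices. The normalized integrand is the
$\beta$-ensemble with potential $V$, and we call $\log Z_N$ the free energy.

Let $V$ be real analytic with $V(x)/\log(1+x^2)\to+\infty$ as $|x|\to\infty$.
Suppose that its equilibrium measure is supported on one interval, which we
scale to $[-1,1]$. By \cite{DKM} the density has the form
\begin{equation}\label{rho}
 \rho(x)=\frac2\pi M(x)\sqrt{1-x^2},
\end{equation}
with $M$ analytic near $[-1,1]$. For the right choice of the constant, the
effective potential
\begin{equation}\label{zeta}
 \zeta(x)=\tfrac12V(x)-\int\log|x-t|\,\rho(t)\,dt-\mathrm{const}
\end{equation}
is zero on $[-1,1]$ and nonnegative elsewhere. The potential is regular if $M>0$
on $[-1,1]$ and $\zeta>0$ outside. In that case $\log Z_N$ has a complete
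asymptotic expansion. This was proved for $\beta=2$ in \cite{EM,BI2}, and for
all $\beta$ by Borot and Guionnet \cite{BG1}, building on \cite{Jo}. Regular
potentials with several intervals are treated in \cite{Sh1,BG2}.

These results exclude zeros of $M$ in $[-1,1]$, which we call singular points.
Singular points occur at phase transitions, where the coefficients of the
expansion diverge. The double scaling limit was introduced in physics to sum
these divergences, see \cite{DGZ}. The prediction is that when $V$ approaches a
singular potential at the right speed, the free energy acquires a finite
singular part, which is a universal function of the rescaled parameters.

For $\beta=2$ much is known from Riemann--Hilbert analysis. At a quadratic zero
inside the support, Bleher and Its \cite{BI1} found a Painlev\'e II correlation
kernel for a quartic potential, and Claeys and Kuijlaars \cite{CK} proved that
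this kernel is universal. The first singular edge is treated in \cite{CV}, and
interior zeros of higher order are discussed in \cite{BE}. For the free energy,
Bleher and Its \cite{BI2} showed that the singular part for the quartic
potential is the logarithm of the Tracy--Widom distribution function. The same
function appears in the unitary matrix integral of \cite{BDJ}.

For general $\beta$, the term of order $N$ is known under weak assumptions
\cite{LS}. For singular potentials there is a central limit theorem for test
functions that satisfy certain linear constraints \cite{BLS}, and zeros of
$\zeta$ outside the support are studied in \cite{FGSW}. The recent
characterizations of local limits in \cite{BH,As} concern regular points. To our
knowledge, neither the coefficient of $\log N$ at a singular potential nor the
existence of the double scaling limit of the free energy was known. We obtain
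both, for every $\beta>0$ and for singular points of every order.

\section{Statement of results}

We write $\gamma=1-\beta/2$ and
\[
 \cI=\iint\log\frac1{|x-y|}\rho(x)\rho(y)\,dx\,dy+\int V\rho\,dx,
 \qquad \cS=\int\rho\log|\rho|\,dx .
\]
If $\zeta>0$ outside $[-1,1]$, then every zero $x^*$ of $M$ in $[-1,1]$ has even
order $2k$. Near it $\rho(x)\sim\mathrm{const}\,|x-x^*|^a$, with $a=2k$ at an
interior point and $a=2k+\frac12$ at an endpoint. We call the exponent $a$ the
\emph{type} of the point. A regular endpoint has $a=\frac12$.

\begin{theorem}\label{thm1}
Let $\beta>0$, let $V$ be as in the introduction, and assume that $\zeta>0$ on
$\R\setminus[-1,1]$. Then there are constants $C_V\in\R$ and $c>0$ such that
\[
 \log Z_N(V)=-\frac\beta2\cI N^2+\frac\beta2N\log N+(b_\beta-\gamma\cS)N
 +\kappa\log N+C_V+O(N^{-c}).
\]
Here $b_\beta$ depends only on $\beta$, and
\begin{equation}\label{kappa}
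 \kappa=\frac12+\frac{(2-\beta)^2}{8\beta}\sum\frac{a^2}{a+1}
 -\frac1{16}\sum_{\mathrm{endpoints}}\frac1{a+1},
\end{equation}
where the first sum runs over the two endpoints and the interior zeros of $\rho$.
\end{theorem}

For regular $V$, (\ref{kappa}) gives the known value $(3+\beta/2+2/\beta)/12$.

In the double scaling limit $V$ depends on $N$. Following \cite{CK}, we describe
it by a density that is allowed to be negative near the singular points. Fix
$\delta\in(0,1)$ and $C_0>1$, and put
\[
 J=[-1-\delta,1+\delta],\qquad \mathcal U=\{z\in\mathbb C:\dist(z,[-1,1])<2\delta\}.
\]
Let $V$ be continuous on $\R$ and analytic on $J$. We call $(N,V)$
\emph{admissible} if there is a function $M$, analytic in $\mathcal U$ and real on
the real line, such that (\ref{rho}) has integral one and the following hold.
\begin{itemize}
\item[(A1)] The function (\ref{zeta}) is zero on $[-1,1]$, and
$\zeta(x)\ge C_0^{-1}\log(2+|x|)$ for $|x|\ge1+\delta/2$.
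\item[(A2)] $M=\widetilde M\prod_jP_j$, where $\widetilde M>0$ on $J$ and
$C_0^{-1}\le|\widetilde M|\le C_0$ in $\mathcal U$. Each $P_j$ is a monic real
polynomial of degree $2k_j\ge2$ attached to its own point $x_j^*\in[-1,1]$.
Distinct points among the $x_j^*$ and $\pm1$ are at least $C_0^{-1}$ apart.
\item[(A3)] Define $a_j$, $A_j$ and $\lambda_j$ by
\[
 \frac2\pi\widetilde M(x)\prod_i(x-x_i^*)^{2k_i}\sqrt{1-x^2}\sim A_j|x-x_j^*|^{a_j}
 \quad(x\to x_j^*),\qquad NA_j\lambda_j^{a_j+1}=1 .
\]
Let $u=(x-x_j^*)/\lambda_j$, or $u=(1-x)/\lambda_j$ if $x_j^*=1$. Then
$P_j(x)=\lambda_j^{2k_j}p_j(u)$, where the coefficients of $p_j$ are bounded by
$C_0$.
\end{itemize}
The coefficients of the monic polynomials $p_j$ are the scaling parameters. A
fixed potential as in Theorem \ref{thm1} is admissible with $p_j(u)=u^{2k_j}$.

For Chebyshev series $f=\sum f_nT_n$ and $g=\sum g_nT_n$ put
$\langle f,g\rangle=\sum nf_ng_n$. If $M>0$ on $[-1,1]$ and $\varphi=\log M$, let
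\begin{equation}\label{R}
 R(M)=\frac{\gamma^2}{4\beta}\langle\varphi,\varphi\rangle
 +\frac{\gamma^2}{\beta}\varphi_0
 -\Big(\frac{5\gamma^2}{12\beta}+\frac1{24}\Big)\big(\varphi(1)+\varphi(-1)\big).
\end{equation}
This is the constant term for a regular potential; compare the formal
computations in \cite{WZ,Ch}. We evaluate it at
\[
 M^+(x)=\widetilde M(x)\prod_j\big((x-x_j^*)^{2k_j}+\lambda_j^{2k_j}\big).
\]
The subscript $G$ refers to $V_G(x)=2x^2$, for which $M=1$. Our main result is
the following.

\begin{theorem}\label{thm2}
For every $\beta>0$ and every type $a\in\{2k,2k+\frac12\}$, $k\ge1$, there is a
continuous function $F_{\beta,a}$ on the monic real polynomials of degree $2k$
such that, for all admissible $(N,V)$,
\begin{equation}\label{main}
\begin{split}
 \log\frac{Z_N(V)}{Z_N(V_G)}={}&-\frac\beta2N^2(\cI-\cI_G)-\gamma N(\cS-\cS_G)
 +R(M^+)\\
 &+\sum_jF_{\beta,a_j}(p_j)+O(N^{-c})
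\end{split}
\end{equation}
as $N\to\infty$. The exponent $c>0$ depends only on $\beta$ and the types, and the
implied constant depends in addition only on $\delta$ and $C_0$. Moreover,
\begin{equation}\label{match}
 F_{\beta,a}(p+s)=\Freg_{\beta,a}(p+s)+O(s^{-c})\qquad\text{as }s\to+\infty,
\end{equation}
with the elementary function $\Freg_{\beta,a}$ of Lemma \ref{lemR}.
\end{theorem}

Thus the singular points contribute additively, and each of them sees the
potential only through its polynomial $p_j$. The constant $C_V$ in Theorem
\ref{thm1} is an explicit functional of $V$ plus the universal numbers
$F_{\beta,a_j}(u^{2k_j})$. For a quadratic interior zero, (\ref{match}) reads
$F_{\beta,2}(u^2+s)=-\frac{(2-\beta)^2}{4\beta}\log s+O(s^{-c})$.

\begin{remark}
Let $V$ be as in Theorem \ref{thm1}, with regular endpoints and a single interior
zero, of order two. The limit studied in \cite{CK} has $n$ particles in the
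potential $V/t$, where $n^{2/3}(t-1)$ converges. By the implicit function theorem,
the endpoints and the function $M$ of the signed measure depend analytically on
$t$. After an affine change of variable $(n,V/t)$ is therefore admissible. By
\cite[Proposition 3.3]{CK}, $p(u)\to u^2+(2\pi)^{-2/3}s$, where $s$ is the
parameter of the Painlev\'e II kernel in \cite[Theorem 2.1]{CK}.

For $\beta=2$ and the even quartic potential, Bleher and Its \cite{BI2} proved
that the free energy is the sum of the analytically continued regular terms and
$\log F_{\rm TW}(s)+o(1)$, where $F_{\rm TW}$ is the Tracy--Widom distribution
function. Hence
\[
 F_{2,2}\big(u^2+(2\pi)^{-2/3}s\big)=\log F_{\rm TW}(s),
\]
and their formula holds for all potentials with this type of singular point.
\end{remark}

We connect $V$ to $V_G$ by a path of potentials along which the zeros of $M$ are
filled in. Two different tools are needed on the two parts of this path.

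\paragraph{Loop equations.}
Once a small power of $N$ has been added to each $p_j$, the derivative of the
free energy can be computed by the method of \cite{Jo,BG1}. The a priori estimate
is a rigidity bound that is insensitive to singular points. It combines Ameur's
identity for Lagrange polynomials \cite{Am} with a maximum principle, in the
spirit of discrepancy estimates for Fekete points \cite{Bl}.

\paragraph{Monotone comparison.}
On the first part of the path the derivative is the mean of a linear statistic on
the microscopic scale. There is no solvable model with which to compare it. We
show instead that it takes nearly the same value in any two ensembles with between
$N$ and $N^2$ particles, and we obtain $F_{\beta,a}$ from Cauchy's criterion. For
this we condition on the particles outside a window, as in \cite{BEY}, and change
variables, as in \cite{Sh2,BFG}. The change of variables is built from a strict
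supersolution, so that the FKG inequality applies. No convexity is used. At an
interior point one also has to average over a phase, much as in \cite{BEYY}.

\paragraph{Outline of the rest of the paper.}
Section 3 contains the rigidity bound and the loop equations. Section 4 treats the
regular part of the path, and Section 5 compares two ensembles near a singular
point. The theorems are proved in Section 6.

\section{Rigidity and Loop Equations}

Throughout, $N$ is large and $\Lambda=(\log N)^3$. Positive constants $C,c$ may
depend on $\beta$, $\delta$, $C_0$ and the types; exponents of $N$ depend only on
$\beta$ and the types. An event holds \emph{typically} if it fails with
probability $O(N^{-D})$ for every $D$. Apart from the proof of Lemma \ref{rig},
all random variables that we integrate are bounded by a fixed power of $N$, so
atypical events will be ignored.

\subsection{The path of potentials}

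Let $M$ be analytic in $\mathcal U$ with $\int\rho=1$. The formula
\[
 \tfrac12V'(z)=\int\frac{\rho(t)}{z-t}\,dt+2M(z)\sqrt{z^2-1}
\]
defines an analytic potential on $J$, because the jumps across $[-1,1]$ cancel.
It has $\zeta=0$ on $[-1,1]$ and $\zeta'=2M\sqrt{x^2-1}$ on $J\setminus[-1,1]$. An
admissible potential agrees with it on $J$ up to a constant. The \emph{ensemble of
$M$} is the corresponding $\beta$-ensemble restricted to $J^N$. If $Z_N^J$ is its
partition function, we put
\[
 \Psi(M)=\log Z_N^J+\frac\beta2N^2\cI+\gamma N\cS .
\]

For $M$ as in (A2), (A3) and $\tau=(\tau_j)$ with $0\le\tau_j\le\tau_*$, define
\begin{equation}\label{Mtau}
 M_\tau=\widetilde M\,(1+Q_\tau)\prod_j(P_j+\tau_j).
\end{equation}
If there are $n$ interior singular points, they cut $[-1,1]$ into $n+1$ intervals.
We take $Q_\tau$ to be the polynomial of degree at most $n$ for which each of these
intervals has the same mass as for $\tau=0$. A nonzero polynomial of this degree
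cannot have zero integral against positive weights on $n+1$ disjoint intervals.
So the linear system for $Q_\tau$ is uniformly invertible if the constant $\tau_*$
is small and $N$ is large. Thus $Q_\tau=O(|\tau|)$, with bounded derivatives in
$\tau$. From $M_{(\tau_*,\dots,\tau_*)}$, which is bounded below on $J$, the path
continues along the straight segment to $M=1$.

All these ensembles satisfy, on their domain,
\begin{equation}\label{hyp}
\begin{gathered}
 |\rho|\le C,\qquad N\!\int\rho^-\le C,\qquad N\zeta\ge-C,\\
 \zeta(x)\ge c\log(2+|x|)\quad\text{for }|x|\ge1+\delta/2,
\end{gathered}
\end{equation}
where $\rho^-$ is the negative part of $\rho$. So does the ensemble on $\R^N$ of
an admissible potential.

\subsection{Rigidity}

Let $\nu=\sum_i\delta_{x_i}-N\rho\,dx$.

\begin{lemma}\label{rig}
Assume {\rm(\ref{hyp})}. Typically, all particles satisfy $|x_i|<1+\delta/2$ and
$N\zeta(x_i)\le(\log N)^{5/2}$, and
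$\sup_x|\nu((-\infty,x])|\le(\log N)^{5/2}$.
\end{lemma}

\begin{proof}
Fix $D$; constants in this proof may depend on it. Put
\[
 W(z)=\int\log|z-t|\,d\nu(t),\qquad W_j(z)=W(z)-\log|z-x_j| .
\]
Moving $x_j$ to $y\in[-1,1]$ multiplies the density of the ensemble by
$\exp\beta(W_j(y)-W_j(x_j)+N\zeta(x_j))$. Integrate this factor over $y$ and
divide by $1+x_j^2$. The result has expectation at most $\pi$. Hence, with
probability at least $1-N^{-D}$, for all $j$,
\begin{equation}\label{lagr}
 \int_{-1}^1e^{\beta W_j(y)}\,dy\le N^{D+2}(1+x_j^2)\,
 e^{\beta(W_j(x_j)-N\zeta(x_j))}.
\end{equation}

The function $W_j$ is subharmonic off $[-1,1]$ and tends to $-\infty$ at infinity.
So its maximum $W_j^*$ over $\mathbb C$ is attained on $[-1,1]$. The potential of
$N\rho$ varies by at most one on discs of radius $N^{-3}$. Cauchy's estimate for
$\prod_{i\ne j}(z-x_i)$ therefore shows the following. If
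$W_j(y)\ge W_j^*-A\log N$, then $W_j\ge W_j(y)-2$ on the disc of radius
$cN^{-3-A}$ about $y$. Using this at the maximum, we get from (\ref{lagr})
\[
 W_j^*\le W_j(x_j)-N\zeta(x_j)+C\log N+\beta^{-1}\log(1+x_j^2).
\]
Since $W_j(x_j)\le W_j^*$, it follows from (\ref{hyp}) that $|x_j|<1+\delta/2$,
that $N\zeta(x_j)\le C\log N$, and that $W_j(x_j)\ge W_j^*-C\log N$.

The maximum $W^*$ of $W$ is also attained on $[-1,1]$, so $W^*\le W_j^*+C$. Using
Cauchy's estimate at $y=x_j$, we find $r=N^{-C}\le N^{-3}$ such that
$W\ge W^*-C\log N$ on all the circles $|z-x_j|=r$. Let $\Omega$ be the part of the
Riemann sphere outside these circles. The function
\[
 W(z)-N\int\big(\log|z-t|-\log|z-x_1|\big)\rho^-(t)\,dt
\]
is superharmonic in $\Omega$ and differs there from $W$ by $O(\log N)$. By the
minimum principle, $W\ge W^*-C\log N$ in $\Omega$. As $W(\infty)=0$, we conclude
that $|W|\le C\log N$ in $\Omega$.

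Consequently $|\nabla W(x+iy)|\le C\log N/y$ for $y\ge2r$. Integrating from $y=2r$
to $y=N$ shows that the conjugate function
\[
 \theta(x)=\frac1\pi\int\arg(x+2ir-t)\,d\nu(t)
\]
is $O(\log^2N)$. The function $\pi^{-1}\arg(x+2ir-t)$ increases from $0$ to $1$,
and it is within $C/N$ of the indicator of $t>x$ when $|t-x|\ge Nr$. Hence
$\theta(x+Nr)-C\le\nu((x,\infty))\le\theta(x-Nr)+C$.
\end{proof}

In particular $Z_N(V)=Z_N^J(1+O(N^{-D}))$ for admissible $V$. Also, typically,
\begin{equation}\label{BV}
 \Big|\int f\,d\nu\Big|\le\Lambda\|f'\|_{L^1}
\end{equation}
for all absolutely continuous $f$, even if the number of particles is anywhere
between $N$ and $N^2$.

\subsection{Loop equations}

For a smooth function $w$ on $J$ write $w[x,y]=(w(x)-w(y))/(x-y)$,
$\partial_w=\sum_iw(x_i)\partial_{x_i}$, and
\[
 A_w=\sum_iw'(x_i)+\beta\sum_{i<j}w[x_i,x_j]-\frac{\beta N}2\sum_iV'(x_i)w(x_i).
\]
Integration by parts gives, for $C^1$ functions $X$ of the particles,
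\begin{equation}\label{ibp}
 \E[A_wX]=-\E[\partial_wX].
\end{equation}
If $w$ does not vanish at the ends of $J$, we cut it off there. By Lemma \ref{rig}
this only adds an error $O(N^{-D})$. In terms of $\nu$,
\begin{equation}\label{loop}
 A_w=\gamma N\int w'\rho\,dx+\Rem(w)-\beta N\int\Xi w\,d\nu,
\end{equation}
where
\begin{align*}
 \Rem(w)&=\gamma\int w'\,d\nu+\frac\beta2\iint w[x,y]\,d\nu(x)\,d\nu(y),\\
 \Xi w(x)&=\tfrac12V'(x)w(x)-\int w[x,t]\rho(t)\,dt
 =\PV\frac{w(t)\rho(t)}{x-t}\,dt+\zeta'(x)w(x).
\end{align*}

Let $d$ be a positive $1$-Lipschitz function on $J$ with
$\int_Jdx/d(x)=O(\log N)$. We call $w$ \emph{$B$-tame} if
$|w^{(n)}|\le Bd^{1-n}$ for $0\le n\le3$.

\begin{lemma}\label{tame}
Typically, $|\Rem(w)|\le CB\Lambda^3$ for every $B$-tame $w$.
\end{lemma}

\begin{proof}
We have $|\partial_x\partial_yw[x,y]|\le CB/(d(x)d(y))$. For $|x-y|\le d(x)/2$
this follows from the bound on $w'''$. Otherwise $d(x),d(y)\le3|x-y|$, and it
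follows from
\[
 \partial_x\partial_yw[x,y]=\frac{w'(x)+w'(y)-2w[x,y]}{(x-y)^2}.
\]
Now integrate by parts in each variable and use Lemma \ref{rig}.
\end{proof}

Let a dot denote the derivative along a path of functions $M$, and put
$H(x)=\int_{-1}^x\dot\rho$. Since $H(\pm1)=0$, the function $H/\rho$ is an analytic
function in $\mathcal U$ divided by $M$.

\begin{lemma}\label{deriv}
Let $\chi$ be smooth on $J$ and equal to one near the real zeros of $M$. Put
\[
 v=-(1-\chi)\frac H\rho,\qquad
 g(x)=\PV_{-1}^1\frac{\chi(t)H(t)}{x-t}\,dt+\chi(x)\dot\zeta(x).
\]
Then, up to the error from the ends of $J$,
\begin{equation}\label{dPsi}
 \dot\Psi=\E\Rem(v)+\gamma N\int(\chi H)'\log|\rho|\,dx-\beta N\,\E\int g\,d\nu .
\end{equation}
\end{lemma}

\begin{proof}
Since $\dot\cI=\int\dot V\rho$, we have
$\dot\Psi=-\frac{\beta N}2\E\int\dot V\,d\nu+\gamma N\int H'\log|\rho|$. By
(\ref{zeta}),
\[
 \tfrac12\dot V(x)=\PV\frac{H(t)}{x-t}\,dt+\dot\zeta(x)+\mathrm{const}.
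\]
Also $\dot\zeta=\zeta'H/\rho$ on $J\setminus[-1,1]$, by analytic continuation. So
$\frac12\dot V=g-\Xi v+\mathrm{const}$. Now use $\E A_v=0$, (\ref{loop}), and
$\int v'\rho=-\int((1-\chi)H)'\log|\rho|$.
\end{proof}

\section{The Regular Part of the Path}

\begin{proposition}\label{reg}
If $\tau_j\ge s_0\lambda_j^{2k_j}$ for all $j$, where $s_0$ exceeds a suitable
constant and is at most $N$, then
\[
 \Psi(M_\tau)-\Psi(1)=R(M_\tau)+O(\Lambda^5/s_0).
\]
\end{proposition}

\begin{proof}
We raise the $\tau_j$ to $\tau_*$ one at a time and then follow the segment to
$M=1$. Put
\[
 d(z)=\min\Big(\delta,\ \min_j\big(|z-x_j^*|+\tau_j^{1/2k_j}\big)\Big),
\]
with $d=\delta$ on the last segment. In the region $\dist(z,J)\le cd(z)$, the
function $|M|$ is comparable to $d^{2k_j}$ near $x_j^*$ and to $1$ elsewhere. Let
$\Gamma$ be a contour around $J$, well inside this region, on which $\dist(z,J)$
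is comparable to $d(z)$ and $\oint_\Gamma|dz|/d=O(\log N)$.

By Lemma \ref{deriv} with $\chi=0$, we have $\dot\Psi=\E\Rem(v)$ with $v=-H/\rho$.
While $\tau_j$ is being raised, $|\dot M|\le C|M|/\tau_j$ in the region, and $H$
vanishes at $\pm1$ and at every $x_i^*$ by the choice of $Q_\tau$. Integrating from
the nearest of these points gives $|v|\le Bd$ in the region, with $B=C/\tau_j$. On
the last segment the same holds with $B=C$. Note that $v(\pm1)=0$. With
$f_z(x)=1/(z-x)$ and $G(z)=\int f_z\,d\nu$,
\begin{equation}\label{contour}
 \Rem(v)=\frac1{2\pi i}\oint_\Gamma\Big(\gamma v'G+\frac\beta2vG^2\Big)dz .
\end{equation}

We compute the first two moments of $G(z)$ for $z\in\Gamma$. By (\ref{BV}),
$|G(z)|\le C\Lambda/d(z)$ typically. The identity
$\mathrm{PV}\int_{-1}^1\sqrt{1-t^2}\,U_{n-1}(t)(x-t)^{-1}dt=\pi T_n(x)$ shows that
$\Xi w=f-f_0$ for $w=(2M)^{-1}\sum f_nU_{n-1}$. For this $w$ we also have
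$\int w\rho g'=\frac12\langle f,g\rangle$. For $f=f_z$ the solution is
\[
 w_z(x)=\frac1{2M(x)(z-x)\sqrt{z^2-1}} .
\]
Put $e(x)=d(x)+|1-x^2|$. By (A3), $NM(x)d(x)e(x)^{1/2}\ge cs_0$ on $J$. Further,
$e(x)\le C(|z^2-1|+|z-x|)$ and $d(z)\le C\min(|z-x|,|z^2-1|)$, so
\[
 |z-x|\,|z^2-1|^{1/2}\ge c\,d(z)e(x)^{1/2}.
\]
Since also $d(x)\le C|z-x|$, the function $w_z$ is $CN/(s_0d(z))$-tame. Let
\[
 G_1(z)=\frac\gamma\beta\int w_z'\rho\,dx=-\frac\gamma{2\beta}\langle f_z,\log\rho\rangle .
\]
By (\ref{loop}) and Lemma \ref{tame}, typically
\[
 G(z)=G_1(z)-\frac{A_{w_z}}{\beta N}+O\Big(\frac{\Lambda^3}{s_0d(z)}\Big).
\]
We apply (\ref{ibp}) with $X=1$ and with $X=G(z)$. In the second case,
(\ref{BV}) gives
$N^{-1}\partial_{w_z}G(z)=\frac12\langle f_z,f_z\rangle+O(\Lambda/(s_0d^2))$, and
$\langle f_z,f_z\rangle=(z^2-1)^{-2}$. Thus
\[
 \E G=G_1+O\Big(\frac{\Lambda^3}{s_0d}\Big),\qquad
 \E G^2=G_1^2+\frac1{2\beta(z^2-1)^2}+O\Big(\frac{\Lambda^4}{s_0d^2}\Big).
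\]
The errors contribute $O(B\Lambda^4\log N/s_0)$ to (\ref{contour}), and so
$O(\Lambda^5/s_0)$ after integration along the path.

It remains to show that the main terms add up to $\dot R$. Let $\varphi=\log M$
and $\psi=\sum n\varphi_nT_n$. Expansion in Chebyshev polynomials gives
\[
 \langle f,\tfrac12\log(1-x^2)\rangle=2f_0-f(1)-f(-1),
\]
and $\langle f_z,\log\rho\rangle=\alpha_1(z)-\alpha_2(z)$ with
\[
 \alpha_1=\frac{2(\psi+1)}{\sqrt{z^2-1}},\qquad
 \alpha_2=2(\log\rho)'=2\varphi'+\frac{2z}{z^2-1}.
\]
Write $(\alpha_1-\alpha_2)^2=-2\alpha_2(\alpha_1-\alpha_2)+\alpha_1^2-\alpha_2^2$.
Inside $\Gamma$ the functions $v\alpha_2$ and $v\alpha_1^2$ are analytic, and
$v\alpha_2^2$ has the residues $v'(\pm1)$. Therefore
\[
 \frac1{2\pi i}\oint v(\alpha_1-\alpha_2)^2dz
 =-4\langle v(\log\rho)',\log\rho\rangle-v'(1)-v'(-1).
\]
The residues of $v/(z^2-1)^2$ are $v'(\pm1)/4$. So the main terms equal
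\[
 -\frac{\gamma^2}{2\beta}\langle v'+v(\log\rho)',\log\rho\rangle
 +\Big(\frac1{16}-\frac{\gamma^2}{8\beta}\Big)\big(v'(1)+v'(-1)\big).
\]
From $\dot\rho=-(v\rho)'$ we get $\dot\varphi=-v'-v(\log\rho)'$, and in particular
$\dot\varphi(\pm1)=-\frac32v'(\pm1)$. The last display is then the derivative of
(\ref{R}). Finally $R(1)=0$.
\end{proof}

For a monic real polynomial $p$ with nonreal roots $u_1,\dots,u_{2k}$ define, for
$a=2k$ and for $a=2k+\frac12$ respectively,
\begin{align*}
 r_a(p)&=-\frac{2\gamma^2}\beta\sum_{\operatorname{Im}u_b>0>\operatorname{Im}u_{b'}}
 \log|u_b-u_{b'}|,\\
 r_a(p)&=-\frac{\gamma^2}\beta\sum_{b,b'}\log\big|\sqrt{-u_b}+\sqrt{-u_{b'}}\big|
 -\Big(\frac{5\gamma^2}{12\beta}+\frac1{24}\Big)\log p(0),
\end{align*}
with principal square roots.

\begin{lemma}\label{lemR}
Put $\Freg_{\beta,a}(p)=r_a(p)-r_a(u^{2k}+1)$. If $\tau_j=s_j\lambda_j^{2k_j}$ with
$C\le s_j\le2N^\varepsilon$, and $\varepsilon$ is small, then
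\[
 R(M_\tau)=R(M^+)+\sum_j\Freg_{\beta,a_j}(p_j+s_j)+O(N^{-c}).
\]
Moreover $R(M^+)=\sum_j\kappa_j\log(1/\lambda_j)+R_0+O(N^{-c})$, where $R_0$ depends
only on $\beta$, $\widetilde M$, the $x_j^*$ and the $k_j$. Here
$\kappa_j=2\gamma^2k_j^2/\beta$ at an interior point and
$\kappa_j=2\gamma^2k_j^2/\beta+5\gamma^2k_j/(6\beta)+k_j/12$ at an endpoint.
\end{lemma}

\begin{proof}
Let $P$ be a monic real polynomial with nonreal roots $(\xi_b+\xi_b^{-1})/2$,
where $|\xi_b|<1$. On $[-1,1]$,
\[
 \log P=-\sum_b\log|2\xi_b|-2\sum_{n\ge1}\frac{T_n}n\sum_b\xi_b^n,\qquad
 \langle\log P,\log P\rangle=-4\sum_{b,b'}\log|1-\xi_b\xi_{b'}| .
\]
We apply this to the polynomial factors of $M_\tau$ and of $M^+$. The $\xi_b$ that
belong to $x_j^*=\cos\vartheta$ are within $O(N^{-c})$ of $e^{\pm i\vartheta}$, and
$Q_\tau=O(N^{-c})$. Every term of (\ref{R}) is Lipschitz in these data, with three
exceptions. At an interior point, for roots in opposite half planes,
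\[
 |1-\xi_b\xi_{b'}|=\frac{\lambda_j|u_b-u_{b'}|}{\sin\vartheta}\,(1+O(N^{-c})).
\]
At an endpoint, for all pairs of its roots,
\[
 |1-\xi_b\xi_{b'}|=\sqrt{2\lambda_j}\,\big|\sqrt{-u_b}+\sqrt{-u_{b'}}\big|\,(1+O(N^{-c})).
\]
Finally, at an endpoint, $P_j(x_j^*)+\tau_j=\lambda_j^{2k_j}(p_j(0)+s_j)$. Inserting
these in (\ref{R}) proves both statements.
\end{proof}

\section{Comparison Near a Singular Point}

\subsection{Statement and notation}

Consider the ensemble of $M_\tau$, with between $N$ and $N^2$ particles and with
$\tau_i\le2N^\varepsilon\lambda_i^{2k_i}$ for all $i$. Fix a singular point $x_j^*$
and use the variable $u$ of (A3). After a reflection we may assume that
$x_j^*\ne1$. Write $p=p_j+\tau_j\lambda_j^{-2k_j}$, and let $m(u)\,du$ be the image
of the equilibrium density multiplied by the number of particles. Put
\[
 m_0(u)=p(u)\ \text{ at an interior point},\qquad
 m_0(u)=p(u)\sqrt{u_+}\ \text{ at an endpoint}.
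\]
There is $c_1>0$ such that, for small $\varepsilon$ and $|u|\le N^{c_1}$, we have
$m=m_0(1+o)$, where $o$ is smooth and is $O(N^{-c_1})$ together with its first
three derivatives. In the same sense the effective potential, multiplied by the
number of particles, is approximated by $\zeta_0$. Here $\zeta_0=0$, except that
$\zeta_0(u)=\pi\int_u^0p(t)\sqrt{-t}\,dt$ for $u<0$ at an endpoint. We fix
\[
 \ell=N^{\varepsilon_0},\qquad L=\ell^2,\qquad Y=\ell^8,
\]
with $\varepsilon_0$ so small that $Y^{a_j+5}\le N^{c_1}$, and we take
$\varepsilon\le\varepsilon_0$. Then the roots of $p$ lie in $|u|\le\ell$.

\begin{proposition}\label{comp}
Let $A$ and $B$ be two such ensembles, with singular points of the same type and
the same polynomial $p$. There is $c_0>0$, depending only on $\beta$, such that for
every Lipschitz function $g$ supported in $[-\ell,\ell]$,
\[
 \Big|\E^A\sum_ig(u_i)-\E^B\sum_ig(u_i)\Big|\le C\Lambda^3\ell^{-c_0}\|g'\|_{L^1}.
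\]
\end{proposition}

Label the particles in increasing order, and let $n(t)$ be the label of the last
particle in $(-\infty,t]$. Put
\[
 \Pi(t)=\int_0^tm_0,\qquad h(t)=n(t)-\Pi(t).
\]
By Lemma \ref{rig}, the labels can be shifted by a deterministic integer so that
typically $|h|\le2\Lambda$ on $[-Y,Y]$. At an endpoint the first label is $1$, and
typically there are no particles to the left of $-\ell$.

Suppose that the particles outside $[-Y,Y]$ obey the bound of Lemma \ref{rig}. Then,
for $|u_i|\le L$, the logarithmic derivative of the density with respect to $u_i$
is $\beta$ times
\begin{equation}\label{force}
 \sum_{l\ne i,\ |u_l|\le Y}\frac1{u_i-u_l}-\PV_{-Y}^Y\frac{m_0(t)}{u_i-t}\,dt
 -\zeta_0'(u_i)+O(\Lambda/Y).
\end{equation}

We use the operator
\[
 \cD f(z)=\PV_{\R}\frac{f(z)-f(t)}{(z-t)^2}\,dt=\PV\frac{df(t)}{z-t},
\]
which is $\pi(-\Delta)^{1/2}$. We need three standard facts, see \cite{La}. First,
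if $f_1\le f_2$ with equality near $z$, then $\cD f_1(z)\ge\cD f_2(z)$. Second,
\begin{equation}\label{power}
 \cD\big(t_+^{\pm1/4}\big)(z)=\frac\pi4\,z^{\pm1/4-1}\qquad(z>0).
\end{equation}
Third, a bounded function $f$ on $|t|>L$ is extended to $|z|<L$ by
\begin{equation}\label{poisson}
 f(z)=\frac1\pi\int_{|t|>L}\sqrt{\frac{L^2-z^2}{t^2-L^2}}\,\frac{f(t)}{|t-z|}\,dt .
\end{equation}
The extension satisfies $\cD f=0$ and $|f^{(n)}(z)|\le C_n(L-|z|)^{-n}\sup|f|$ in
$(-L,L)$.

\subsection{The phase at an interior point}

The kernel of (\ref{poisson}) at $z=0$ is a probability density. Choose a smooth
probability density $\varpi$ within $CL^{-1/2}$ of it in $L^1$, supported in
$L+1\le|t|\le L^2$ and with $\|\varpi'\|_{L^1}\le C$. Define the phase
\[
 \theta=\int h(t)\varpi(t)\,dt .
\]
It is determined by the labelled particles outside $(-L,L)$. Shifting the labels
changes it by an integer.

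\begin{lemma}\label{phase}
The distribution function of the fractional part of $\theta$ is within
$C\ell^{-c_0}$ of the uniform one, for some $c_0=c_0(\beta)\in(0,\frac14]$.
\end{lemma}

\begin{proof}
We use a logarithmic cutoff, as in the Mermin--Wagner argument. Let $\psi(t)$ be a
fixed smooth function of $\log|t|/\log\ell$ that equals $1$ for $L\le|t|\le L^2$ and
is supported in $\ell^{3/2}\le|t|\le\ell^5$. Since
$|\psi(s)-\psi(t)|\le C|\log|s/t||/\log\ell$,
\[
 \sigma^2:=\beta\int\psi\,\cD\psi
 =\frac\beta2\iint\psi[s,t]^2\,ds\,dt\le\bar\sigma^2:=\frac{C_\beta}{\log\ell}.
\]
We apply (\ref{ibp}) and (\ref{loop}) in the variable $u$, with $v=\psi/m$. This
function is $C\ell^{-3}$-tame for $d=|u|+\ell$. Let
\[
 f(u)=\PV\frac{\psi(t)}{u-t}\,dt,\qquad X=\beta\int f\,d\nu-\gamma\int v'm .
\]
Then $f'=\cD\psi$, and $|f^{(n)}|\le Cd^{-n}$ for $n=1,2$. By Lemma \ref{tame} and
(\ref{BV}), typically,
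\[
 A_v=-X+O(\Lambda^3\ell^{-3}),\quad
 \partial_vX=\sigma^2+O(\Lambda\ell^{-3}),\quad
 \partial_v\theta=-1+O(\Lambda\ell^{-3}).
\]
For an integer $1\le n\le\ell$ put $\phi(y)=\E\exp(-2\pi in\theta+iyX)$. By
(\ref{ibp}),
\[
 \phi'(y)=-(2\pi n+\sigma^2y)\phi(y)+O\big((n+|y|)\Lambda^3\ell^{-3}\big).
\]
Multiply by $\exp(2\pi ny+\sigma^2y^2/2)$ and integrate from
$y=-2\pi n/\bar\sigma^2$ to $0$. The factor is at most one on this interval, so
\[
 |\E e^{-2\pi in\theta}|\le e^{-2\pi^2n^2/\bar\sigma^2}+Cn^2\Lambda^4\ell^{-3}.
\]
The Erd\H os--Tur\'an inequality completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{comp}}

Put $\eta=\Lambda\ell^{-c_0}$. We prove that
\begin{equation}\label{onesided}
 \E^A\sum_{i\in\mathbb I}f(u_i)\le\E^B\sum_{i\in\mathbb I}f(u_i)+C\eta\Lambda^2
\end{equation}
for every nondecreasing $f$ with values in $[0,1]$ that is constant on both sides of
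$[-\ell,\ell]$. Here $\mathbb I$ is the set of labels specified in Step 1, and it
typically contains all particles in $[-\ell,\ell]$. The proposition follows by
exchanging $A$ and $B$ and writing $g$ as a difference of monotone functions.

\paragraph{Step 1: conditioning.}
At an interior point, shift the labels once more, so that $\theta\in[0,1)$ in both
ensembles. By Lemma \ref{phase} the ensembles can then be coupled so that
$|\theta^A-\theta^B|\le C\ell^{-c_0}$. At an endpoint take any coupling. In both
cases $|h|\le5\Lambda$ on $[-Y,Y]$, typically.

Let $\mathbb I$ be the set of labels strictly between $\Pi(-L+1)$ and $\Pi(L-1)$. We
call these particles inner and the others outer. Let $i_-$ and $i_+$ be the outer
labels next to $\mathbb I$. At an endpoint there is no $i_-$, and statements about it
are to be omitted. Typically the particles $i_\pm$ are within $O(\Lambda/L^2)$ of
$\pm(L-1)$. The shift of labels is then determined by the outer particles. So,
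given the outer particles, the inner ones have the usual conditional density on the
interval between the particles $i_-$ and $i_+$.

We fix outer configurations $(y_i)$ for $A$ and $(y_i')$ for $B$ whose phases match
as above, and given which the rigidity bounds have conditional probability at least
$1-N^{-5}$. Typical outer configurations have this property, by Markov's
inequality. It suffices to prove (\ref{onesided}) for the conditional expectations.

\paragraph{Step 2: a supersolution.}
Let $G_0=h^B-h^A$ for $L<|t|<Y$ and $G_0=0$ for $|t|\ge Y$. At an interior point,
extend $G_0$ by (\ref{poisson}) and put
\[
 G_1(t)=G_0(t)+C_1\Lambda\big((L-t)_+^{-1/4}+(L+t)_+^{-1/4}\big).
\]
At an endpoint put $G_1(t)=C_1\Lambda(t_+/L)^{1/4}$. For a large constant $C_1$,
\begin{equation}\label{dom}
 G_1\ge G_0\ \text{ for }|t|>L,\qquad G_1\ge11\Lambda\ \text{ for }L-2\le|t|<L,
\end{equation}
where at an endpoint the second inequality is meant for $t>0$. Let $\chi_1$ be a
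fixed smooth cutoff function of $t/\ell$ that equals $1$ for $|t|\le3\ell$ and $0$ for
$|t|\ge4\ell$. Put $G_2=(1-\chi_1)G_1$. We claim that
\begin{equation}\label{super}
 \cD G_2(z)\ge c\Lambda L^{-5/4}-\frac{C\eta\ell}{\ell^2+z^2}
\end{equation}
for $|z|<L$, with $z\ge-\ell$ at an endpoint.

At an interior point, $\cD G_1\ge c\Lambda L^{-5/4}$ by (\ref{power}). The phases
match, so
\[
 G_0(0)=\theta^B-\theta^A+O(\Lambda L^{-1/2})=O(\eta).
\]
Also $G_0'=O(\Lambda/L)$ on $[-L/2,L/2]$, and similarly for higher derivatives.
Hence $|(\chi_1G_1)^{(n)}|\le C\eta\ell^{-n}$ for $n\le2$, and (\ref{super}) follows.

At an endpoint, $\cD G_2\ge\cD G_1\ge c\Lambda/L$ for $8\ell\le z<L$. For
$|z|\le8\ell$, scaling gives $|\cD G_2|\le C\Lambda(\ell/L)^{1/4}/\ell\le C\eta/\ell$.
This proves (\ref{super}).

\paragraph{Step 3: change of variables.}
Let $w$ be $G_2$ multiplied by a smooth cutoff that equals $1$ for $|t|\le L-\frac12$
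and $0$ for $|t|\ge L-\frac14$. Define $S(t)$, close to $t$, by
\[
 \Pi(S(t))=\Pi(t)-w(t)
\]
on the support of $w$, and put $S(t)=t$ elsewhere. On that support $m_0\ge ct^2$.
At an interior point $|w^{(n)}(t)|\le C(\eta+\Lambda|t|/L)$ for $n\le3$, and we use
$\Lambda/(L|t|)\le\Lambda^2L^{-1/2}t^{-2}+L^{-3/2}$. At an endpoint
$|w^{(n)}(t)|\le C\Lambda(t/L)^{1/4}$ and $m_0\ge ct^{5/2}$. In both cases
\begin{equation}\label{mu}
 |(S-\mathrm{id})^{(n)}(t)|\le C\mu(t)\quad(n\le3),\qquad
 \mu(t)=\frac\eta{\ell^2+t^2}+L^{-3/2}.
\end{equation}
So $S$ is an increasing diffeomorphism. Its inverse $T$ is the identity on
$[-3\ell,3\ell]$. By (\ref{dom}), $T(y'_{i_\pm})>y_{i_\pm}$. Put
$I=(T(y'_{i_-}),y_{i_+})$, with $I=(-\infty,y_{i_+})$ at an endpoint.

Let $P^A(z)$ be the conditional density of the inner particles of $A$. Let $P^B(z)$
be the conditional density of the images under $T$ of the inner particles of $B$.
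For $i\in\mathbb I$ let $\mathcal B_i$ be the smallest interval containing all
$u\in[-L,L]$ with $|\Pi(u)-i|\le C_2\Lambda$, restricted to $u\ge-\ell$ at an
endpoint. Let $\mathcal B=\prod_i\mathcal B_i$. For a large constant $C_2$, this box
has probability at least $1-N^{-5}$ under both $P^A$ and $P^B$, and the set
$\mathcal B_I$ of ordered configurations in $\mathcal B\cap I^{\mathbb I}$ has positive
volume. The negative part of $m_0$ has bounded mass. Hence each point lies in
$O(\Lambda)$ of the intervals $\mathcal B_i$, and $h=O(\Lambda)$ for every
configuration in $\mathcal B$.

\paragraph{Step 4: comparison of the forces.}
Let $z\in\mathcal B_I$. Define
\[
 \mathcal K(x,t)=\frac{S'(x)}{S(x)-S(t)}-\frac1{x-t},\qquad
 d\nu'=\sum_{i\in\mathbb I}\delta_{z_i}+\sum_{i\notin\mathbb I}\delta_{T(y_i')}
 -(m_0-w')\,dt .
\]
Define $G$ on $[-Y,Y]$ by $G=w$ on $I\cap[-Y,Y]$ and
\[
 dG=w'\,dt+\sum_{i\notin\mathbb I}\big(\delta_{T(y_i')}-\delta_{y_i}\big),
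\]
where each sum runs over the outer particles of the ensemble in question. Put $G=0$
outside $[-Y,Y]$. We use (\ref{force}) for both ensembles, and in the integral for
$B$ we substitute $t\mapsto S(t)$, noting that $m_0(S)S'=m_0-w'$. The terms with
$\zeta_0'$ cancel, because $S$ is the identity where $\zeta_0'\neq0$. The result is
\begin{equation}\label{ratio}
\begin{split}
 \frac1\beta\,\partial_{z_i}\log\frac{P^B}{P^A}
 ={}&\cD G(z_i)+\int_{-Y}^Y\mathcal K(z_i,t)\,d\nu'(t)\\
 &+\Big(\frac1\beta-\frac12\Big)\frac{S''(z_i)}{S'(z_i)}+O(\Lambda/Y).
\end{split}
\end{equation}

We claim that $G\le G_2$, with equality on $I$. Between $y_{i_\pm}$ and
$T(y'_{i_\pm})$ we have $G\le w=G_2$ by construction. Outside both inner intervals
$G=h^B\circ S-h^A$. This is at most $10\Lambda$ for $|t|<L$, and it equals $G_0$ for
$|t|>L$. So the claim follows from (\ref{dom}). Hence $\cD G(z_i)\ge\cD G_2(z_i)$.

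Next, (\ref{mu}) gives
\[
 |\partial_t\mathcal K(x,t)|
 =\Big|\frac{S'(x)S'(t)}{(S(x)-S(t))^2}-\frac1{(x-t)^2}\Big|
 \le C\,\frac{\mu(x)+\mu(t)}{1+(x-t)^2}.
\]
The measure $\nu'$ has a primitive that is $O(\Lambda)$ on $[-Y,Y]$. So the last three
terms in (\ref{ratio}) are $O(\Lambda\mu(z_i))$. Since $L^{-3/2}$ is much smaller than
$L^{-5/4}$, and $\Lambda\le\ell$, we get from (\ref{super})
\[
 \partial_{z_i}\log\frac{P^B}{P^A}\ge-\frac{C_3\eta\ell}{\ell^2+z_i^2}.
\]
Thus $\widehat P/P^A$ is increasing on the convex set $\mathcal B_I$, where
\[
 \widehat P(z)=P^B(z)\exp\Big(C_3\eta\sum_{i\in\mathbb I}\arctan(z_i/\ell)\Big).
\]

\paragraph{Step 5: the FKG inequality.}
Suppose that a probability density $P$ on $\R^n$ satisfies
$P(z\vee z')P(z\wedge z')\ge P(z)P(z')$. Then bounded increasing functions are
nonnegatively correlated \cite{KR}. In particular, multiplying $P$ by an increasing
function makes it stochastically larger. The condition holds for
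$\prod_{i<l}(z_l-z_i)_+^\beta$. It is preserved by one-particle factors, by
restriction to boxes, and by applying an increasing map to all coordinates. So it
holds for $P^A$ and $\widehat P$ restricted to $\mathcal B$ or to $\mathcal B_I$.

The event that all $z_i$ lie in $I$ is increasing under $P^A$ and decreasing under
$\widehat P$. With $\preceq$ for the stochastic order of the normalized
restrictions, we obtain
\[
 P^A|_{\mathcal B}\preceq P^A|_{\mathcal B_I}\preceq\widehat P|_{\mathcal B_I}
 \preceq\widehat P|_{\mathcal B}.
\]
On $\mathcal B$, the sums $\sum f(z_i)$ and $\sum\arctan(z_i/\ell)$ vary by
$O(\Lambda)$. So replacing $\widehat P$ by $P^B$ changes the mean of $\sum f(z_i)$ by
$O(\eta\Lambda^2)$. Removing the restriction to $\mathcal B$ costs $O(N^{-4})$.
Finally $f\circ T=f$. This proves (\ref{onesided}). \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

For $M$ as in (A2), (A3) put
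\[
 \Phi(M)=\Psi(M)-\Psi(1)-R(M^+).
\]
By Lemma \ref{rig}, formula (\ref{main}) is equivalent to
$\Phi(M)=\sum_jF_{\beta,a_j}(p_j)+O(N^{-c})$.

For a type $a$ and a polynomial $p$ we define a \emph{model} with $N$ particles. It
has a single singular point, at $0$ or at $-1$, with polynomial $p$, and
$\widetilde M$ is constant. The conditions $\int\rho=1$ and (A3) give an equation
$\lambda^{a+1}(1+O(\lambda))=\mathrm{const}/N$. For large $N$ it has a unique small
solution, which is continuous in $p$. Let $\Phi_{N,a}(p)$ be the value of $\Phi$ for
this model. It is continuous in $p$.

\begin{proposition}\label{cauchy}
For $M$ as in {\rm(A2), (A3)}, with any number of particles between $N$ and $N^2$,
\[
 \Phi(M)=\sum_j\Phi_{N,a_j}(p_j)+O(N^{-c}).
\]
\end{proposition}

\begin{proof}
Let $N'$ be the number of particles. Put $s_0=N^\varepsilon$ and $K=s_0^2$, where
$\varepsilon$ is so small that $K^4\le\ell$ and $s_0K^2\le\ell^{c_0/2}$. We raise each
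$\tau_j=s\lambda_j^{2k_j}$ in turn from $s=0$ to $s=s_0$. Let $\Delta_j$ be the increment
of $\Psi(M_\tau)$ during the $j$th step. By Proposition \ref{reg} and Lemma \ref{lemR},
\begin{equation}\label{Phi}
 \Phi(M)=\sum_j\big(\Freg_{\beta,a_j}(p_j+s_0)-\Delta_j\big)+O(N^{-c}).
\end{equation}
The same holds for the models. So it is enough to show that $\Delta_j$ is within
$O(N^{-c})$ of the corresponding increment for the model with type $a_j$, polynomial
$p_j$ and $N$ particles.

We use Lemma \ref{deriv}, with the dot denoting $\partial/\partial s$, and with
\[
 \chi(x)=\sum_i\chi_0\Big(\frac{x-x_i^*}{K\lambda_i}\Big),\qquad
 d(x)=\min_i\big(|x-x_i^*|+K\lambda_i\big).
\]
Here $\chi_0$ is a fixed even smooth function that equals $1$ on $[-1,1]$ and $0$
outside $[-2,2]$. Where $\chi\ne1$, the function $M_\tau$ is comparable to $d^{2k_i}$
near $x_i^*$ and to $1$ elsewhere. Near every $x_i^*$ we have
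$|\dot M_\tau|\le CK^{-2}d^{2k_i}$, elsewhere $|\dot M_\tau|\le CK^{-2}$, and there are
corresponding bounds for the derivatives. Since $H$ vanishes at $\pm1$ and at all
$x_i^*$, it follows that $v$ is $CK^{-2}$-tame. So the first term of (\ref{dPsi}) is
$O(\Lambda^3K^{-2})$.

In the other two terms we pass to the variables $u$. In the rest of this proof,
\emph{negligible} means $O(N^{-c_1}K^C\Lambda)$; for small $\varepsilon$ this is
$O(K^{-1})$. Near $x_i^*$ with $i\ne j$ we have $\dot M_\tau=O(\lambda_j^{2k_j})M_\tau$, so
these points contribute negligibly. Near $x_j^*$, for $|u|\le2K$,
\[
 N'H\approx H_0(u),\qquad N'\dot\zeta\approx\dot\zeta_0(u),
\]
up to terms that are negligible in $C^{1,1/2}$. At an interior point $H_0=u$ and
$\dot\zeta_0=0$. At an endpoint $H_0=\frac23u_+^{3/2}$ and
$\dot\zeta_0=\frac{2\pi}3(-u)_+^{3/2}$.

Up to a negligible error, the second term of (\ref{dPsi}) is therefore
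\[
 \gamma\int\big(\chi_0(u/K)H_0(u)\big)'\log|m_0(u)|\,du,
\]
where $m_0$ is formed with $p=p_j+s$. We used here that constants integrate to zero
against $(\chi H)'$. This expression is the same for $M$ and for the model.

In the third term, $N'g$ differs by a function of negligible total variation from
\[
 g_0(u)=\PV\frac{\chi_0(t/K)H_0(t)}{u-t}\,dt+\chi_0(u/K)\dot\zeta_0(u).
\]
This function depends only on $K$ and the type. By scaling, $\|g_0'\|_{L^1}\le CK^2$,
and $|g_0^{(n)}(u)|\le CK^3|u|^{-1-n}$ for $|u|\ge4K$, $n=0,1$. So $g_0=g_1+g_2$, with
$g_1$ Lipschitz and supported in $[-K^4,K^4]$, with $\|g_1'\|_{L^1}\le CK^2$, and with
$\|g_2'\|_{L^1}\le C/K$. By (\ref{BV}),
\[
 N'\,\E\int g\,d\nu=\E\sum_ig_1(u_i)-\int g_1m_0\,du+O(\Lambda/K).
\]
By Proposition \ref{comp}, the values of the right-hand side for $M$ and for the
model differ by $O(\Lambda^3K^2\ell^{-c_0}+\Lambda/K)$.

We integrate over $0\le s\le s_0$. The two increments then differ by
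$O(\Lambda^3\ell^{-c_0/2}+\Lambda^3/s_0)$, which is $O(N^{-c})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Applied to the models themselves, Proposition \ref{cauchy} gives
\[
 |\Phi_{N',a}(p)-\Phi_{N,a}(p)|\le CN^{-c}\qquad(N\le N'\le N^2).
\]
These errors are summable along $N,N^2,N^4,\dots$. Hence $\Phi_{N,a}(p)$ converges to
a limit $F_{\beta,a}(p)$, with error $O(N^{-c})$, uniformly for $p$ in bounded sets. The
limit is continuous. Proposition \ref{cauchy} with $N'=N$ now gives (\ref{main}).

All estimates remain valid, uniformly, if a constant $s\in[0,N^\varepsilon]$ is added to
$p$ from the start. Indeed, $s$ can be counted as part of $\tau\lambda^{-2k}$, which we
allowed to be as large as $2N^\varepsilon$. So
$F_{\beta,a}(p+s)=\Phi_{N,a}(p+s)+O(N^{-c})$ whenever $N^\varepsilon\ge s$. Take
$N=\lceil s^{1/\varepsilon}\rceil$. Then Proposition \ref{reg} and Lemma \ref{lemR} apply
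directly to the model, and they give
$\Phi_{N,a}(p+s)=\Freg_{\beta,a}(p+s)+O(N^{-c})$. This proves (\ref{match}), after
decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For small $\delta$ and large $C_0$, the pair $(N,V)$ is admissible for all $N$, with
$p_j=u^{2k_j}$. The integral $Z_N(V_G)$ is a Selberg integral. Its expansion has the
stated form with $\kappa=(3+\beta/2+2/\beta)/12$, see \cite{BG1}, and this is
(\ref{kappa}) for two regular endpoints. By (\ref{main}) and Lemma \ref{lemR}, the point
$x_j^*$ adds $\kappa_j/(a_j+1)$ to the coefficient of $\log N$. At an interior point,
\[
 \frac{\kappa_j}{a_j+1}=\frac{\gamma^2}{2\beta}\,\frac{a_j^2}{a_j+1}.
\]
At an endpoint,
\[
 \frac{\kappa_j}{a_j+1}=\Big(\frac{\gamma^2}{2\beta}\,\frac{a_j^2}{a_j+1}-\frac1{16(a_j+1)}\Big)
 -\Big(\frac{\gamma^2}{12\beta}-\frac1{24}\Big),
\]
and the last bracket is the contribution of a regular endpoint. Since
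$\gamma^2/(2\beta)=(2-\beta)^2/(8\beta)$, we obtain (\ref{kappa}).
\end{proof}

\begin{remark}
We have not treated supports with several intervals, where theta functions enter
\cite{BG2}, or zeros of $\zeta$ at a positive distance from the support. Small gaps and
small new intervals that open at a singular point are included: they correspond to
polynomials $p_j$ that take negative values. The functions $F_{\beta,a}$ are constructed
as limits, and we identify one of them in closed form only for $\beta=2$ and $a=2$.
\end{remark}

\end{document}
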